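\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}{Definition}

\begin{document}

\title[Critical norm for the 3D Zakharov system]{Blow-up of the critical norm for the 3D Zakharov system}
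\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an energy class solution of the three-dimensional Zakharov system is global, and bounded in the energy space, whenever its ion density stays bounded in the scaling critical space $H^{-1/2}$. No symmetry or smallness is assumed. Hence the critical norm of the density is unbounded in every collapse, and we show that it is also unbounded for every solution of negative energy. The proof has two parts. A virial estimate that uses no center reduces the problem to blow-up at the self-similar rate of the wave equation. That rate is then excluded by a Liouville theorem for the adiabatic limit of the system.
\end{abstract}

\maketitle

\section{Introduction}

In the scalar model of Zakharov \cite{Z}, the envelope $u:\R^{1+d}\to\C$ of a Langmuir wave and the fluctuation $n:\R^{1+d}\to\R$ of the ion density obey
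\EQ{\label{Zak2}
 i\p_tu-\Delta u=nu,\qquad \p_t^2n-\Delta n=-\Delta|u|^2 .}
We take $d=3$ and use the Hamiltonian form
\EQ{\label{Zak}
 i\p_tu-\Delta u=nu,\qquad \p_tn+\na\cdot v=0,\qquad \p_tv+\na n=\na|u|^2,}
where $v$ is a real curl-free vector field. The mass and the energy
\EQ{
 M:=\int|u|^2dx,\qquad E:=\int \tfrac12(|\na u|^2-n|u|^2)+\tfrac14(n^2+|v|^2)\,dx}
are conserved. The Cauchy problem is locally wellposed in the energy space $H^1\times L^2\times L^2$, with persistence of regularity and with an existence time bounded below in terms of the norm \cite{BC,GTV}. By a solution we always mean one given by this theory.

The two equations in \eqref{Zak2} have no common scaling. The wave scaling
\EQ{\label{scaling}
 (u,n,v)\mapsto(\ell u,\ell^2n,\ell^2v)(\ell t,\ell x)}
preserves every term except $i\p_tu$, which becomes $i\ell\p_tu$. It leaves $\|n\|_{\dot H^{-1/2}}$ invariant, and $L^2\times H^{-1/2}$ is the critical space for $(u,n)$ in the sense of Ginibre, Tsutsumi and Velo \cite{GTV}. Bejenaru and Herr \cite{BH} proved local wellposedness arbitrarily close to it.

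For large data in 3D, most of what is known concerns radial solutions. Merle \cite{M1} proved that those of negative energy blow up in finite or infinite time, and the dynamics below and slightly above the ground state were classified in \cite{GNW,GN}. Finite time blow-up was obtained only recently. Yin \cite{Y} constructed asymptotically self-similar solutions, and Liu \cite{L} proved that all radial solutions of negative energy blow up in finite time. For a general singularity, Colliander, Czubak and Sulem \cite{CCS} gave lower bounds on the growth of subcritical norms. Without symmetry, the virial identity is hard to use, because the system has neither Galilei nor Lorentz invariance to fix a center. Candy and Nakanishi \cite{CN} overcame this in 4D for a single precompact solution below the ground state, and so completed the proof of scattering there.

This paper asks whether a singularity can form while the critical norm stays bounded. Such a question is not decided by the local theory. The answer is negative for the Navier--Stokes equations, by Escauriaza, Seregin and \v Sver\'ak \cite{ESS}, and for radial solutions of the 3D cubic Schr\"odinger equation, by Merle and Rapha\"el \cite{MR}. It is positive for the 4D Zakharov system, where the critical space for $n$ is $L^2$, by Krieger and Schmid \cite{KS}. We settle the 3D case for all solutions, using only the density.

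\begin{thm}[The critical norm of the density controls the solution]\label{thm:main}
Let $(u,n,v)$ be a solution of \eqref{Zak} in the energy space on $\R^3$, with maximal forward lifespan $[0,T_+)$. Suppose that
\EQ{\label{A}
 \sup_{0\le t<T_+}\|n(t)\|_{H^{-1/2}}\le A<\infty .}
Then $T_+=\infty$, and $\sup_{t\ge0}\|(u,n,v)(t)\|_{H^1\times L^2\times L^2}$ is bounded by a constant depending only on $A$ and on the norm of the initial data.
\end{thm}

\begin{cor}[Blow-up of the critical norm]\label{cor:main}
If $T_+<\infty$, or the solution is unbounded in the energy space on $[0,T_+)$, or $E<0$, then
\EQ{ \limsup_{t\to T_+}\|n(t)\|_{H^{-1/2}}=\infty .}
\end{cor}

To our knowledge Theorem \ref{thm:main} is new even for radial solutions, and even if $v$ is also assumed bounded in $H^{-1/2}$. One should not expect the index $-1/2$ to be improvable. In the collapse constructed in \cite{Y}, the leading term of $n$ tends to a non-zero multiple of $|x|^{-2}$, which lies in $H^s_{loc}$ exactly when $s<-1/2$. We do not decide whether the upper limit in Corollary \ref{cor:main} is a limit, nor whether $E<0$ forces $T_+<\infty$ for non-radial solutions.

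Under \eqref{A} there may be many concentrating bubbles, at unrelated scales and moving at any speed, and we do not try to follow them. Instead we regard the momentum and the stress as a divergence-free $3\times4$ matrix field in space-time. By \eqref{A}, the potential energy is carried by a set of dimension less than two over a long range of scales. On such a set the local averages of the matrix have rank at most one, up to a small error, so the stress vanishes in two spatial directions. This is enough for a virial estimate. Combined with a convexity argument, it shows that blow-up can occur only at the self-similar rate of \eqref{scaling}.

At that rate we pass to the limit $\ell\to0$. The Schr\"odinger equation degenerates into the condition that $u$ be a mixture of eigenfunctions of $-\Delta-n(t)$. Since the final density belongs to $H^{-1/2}$, the limit density vanishes at the blow-up time, and so does the momentum. The decay of the eigenfunctions then allows a second virial argument, which gives a contradiction.

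Several ingredients are borrowed. The relation between rank and dimension for divergence-free measures is due to De Philippis and Rindler \cite{DR} and to Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR}. We need a version on finitely many scales, and prove it by counting scales in the spirit of \cite{HS}. Virial identities in transverse directions were used by Pausader \cite{P}, and the convexity argument goes back to Levine \cite{Le}. The wave scaling was applied to 2D Zakharov blow-up by Merle \cite{M2}. The use of the final trace follows \cite{ESS,MR}. The displacement variable $b$ below is the one used in \cite{CN}. Beyond the local theory and standard analysis, the only result we use without proof is the theorem of Koch and Tataru \cite{KT}, stated in Section \ref{sec:limit}.

\subsection{Outline}
Section \ref{sec:virial} proves the virial estimate. Section \ref{sec:rate} deduces the bound for global solutions and the self-similar bound for blow-up solutions. Section \ref{sec:limit} constructs the adiabatic limits and confines them to a cone. Section \ref{sec:proof} excludes these limits and proves Theorem \ref{thm:main} and Corollary \ref{cor:main}.

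\subsection{Notation}
We write $D=\sqrt{-\Delta}$, $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, $(f,g)=\int f\bar g\,dx$ and $\LR{f|g}=\re(f,g)$. Open balls are denoted by $B_r(z)$. The operators $P_\mu$ ($\mu\in2^{\mathbb Z}$), $P_{\le\mu}$ and $P_{>\mu}$ are smooth Littlewood--Paley projections. We put
\EQ{
 \rho:=|u|^2,\qquad q:=|\na u|^2+\tfrac12(n^2+|v|^2),\qquad K(t):=\int q\,dx,}
so that $2E=K-\int n\rho\,dx$. We use freely that $\dot H^{1/2}\subset L^3$ and $\|\na|f|^2\|_{3/2}\lec\|\na f\|_2^2$.

For $\eta>0$, the \emph{concentration set} of a function $f$ of $x$, or of $(t,x)$, is
\EQ{ Z_\eta(f):=\{|P_\mu f|>\eta\mu\ \text{ for some }\mu\in2^{\mathbb Z}\}.}
Let $G=\sup_\mu\mu^{1/2}|P_\mu f|$, so that $\|G\|_2\lec\|f\|_{\dot H^{1/2}}$. Outside $Z_\eta(f)$ we have $|f|\le\sum_\mu\min(\eta\mu,\mu^{-1/2}G)\lec\eta^{1/3}G^{2/3}$, as in Hedberg \cite{H}. Hence
\EQ{\label{Hedberg}
 \|f\|_{L^3(\R^3\setminus Z_\eta(f))}\lec\eta^{1/3}\|f\|_{\dot H^{1/2}}^{2/3}.}

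\section{A virial estimate without a center}\label{sec:virial}

In this section $\|n(t)\|_{H^{-1/2}}\le A$ on the time interval considered, and constants may depend on $A$ and on upper bounds for $M$ and $|E|$. Let $\Pi$ be the Fourier multiplier with symbol $1_{|\xi|>1}$, and define
\EQ{ b:=D^{-2}\na\Pi n,\qquad L(t):=\LR{b|v}.}
Then $\na\cdot b=-\Pi n$, $\p_tb=\Pi v$ and $\|b\|_{H^{1/2}}\lec A$. Moreover
\EQ{\label{Ldot}
 L=\tfrac12\p_t\|b\|_2^2,\qquad \dot L=\|\Pi v\|_2^2-\|\Pi n\|_2^2+\LR{b|\na\rho}=O(K).}

\begin{thm}[Virial estimate]\label{thm:virial}
Let $I$ be a compact interval of length at most $1$ in the lifespan, and $d(t):=\dist(t,\p I)$. Let $\chi\ge0$ be Lipschitz on $I$, with $\chi=0$ on $\p I$ and $|\chi'|\le2\chi/d$. Then
\EQ{\label{virial}
 \int_I\chi K\,dt\le C_1\int_I\chi\dot L\,dt+C_2\int_I\frac{\chi}{d}\,dt,}
where $C_1,C_2>0$ do not depend on $I$ or $\chi$.
\end{thm}

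\subsection{The momentum identity}
Let $j:=\im(u\na\bar u)$, and for a scalar function $w$ let
\EQ{
 \sT(w):=2\re(\na u\otimes\na\bar u)+v\otimes v+\big(\tfrac12(n^2-|v|^2)-w\big)\mathrm{Id}.}
The local conservation laws of mass and momentum are
\EQ{\label{momentum}
 \p_t\rho+2\na\cdot j=0,\qquad \p_t(j+nv)+\na\cdot\sT(n\rho)=\tfrac12\na\Delta\rho .}
They follow by direct computation for smooth solutions, and by approximation they hold as distributions in the energy class. For a unit vector $a\in\R^3$, the trace of $\sT(w)$ over the plane $a^\perp$ satisfies
\EQ{\label{trace}
 \tr_{a^\perp}\sT(w)=2(q-w)-2|a\cdot\na u|^2-|v|^2-|a\cdot v|^2 .}
Thus the energy is non-negative wherever the stress vanishes in two directions.

\subsection{Divergence-free fields on small sets}
For a finite measure $\om$ on $\R^4$, we write $\|\om\|$ for its mass and $F_Q$ for the $\om$-average of $F$ over $Q$.

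\begin{lem}\label{lem:cubes}
Let $\beta\in2^{-\mathbb N}$ be small enough, $0<\sigma<1$, and $R\ge R_0(\beta,\sigma)$. Let $\om$ be a finite Borel measure on $\R^4$, and $F$ a Borel map into a Euclidean space with $|F|\le1$. Let $Z$ be a Borel set covered by at most $R^{3/2}$ balls of radius $r_1$. For each $z\in Z$, let at most $(\log R)^{2/3}$ radii be declared exceptional.

Then there are finitely many disjoint cubes $Q$, with $\om(Q)>0$ and side lengths $r\in2^{\mathbb Z}r_1\cap[r_1,Rr_1]$, such that $\om(Z\setminus\bigcup Q)\le500\beta\|\om\|$ and each of them has the following properties.
\begin{enumerate}
\item There is $z\in Z$, for which $r$ is not exceptional, such that $B_{\beta r}(z)\subset Q$ and $\om(B_{3\beta^{20}r}(z))\ge\beta^{35}\om(Q)$.
\item $|\int\phi\,(F-F_Q)\,d\om|\le\sigma r\|\na\phi\|_\infty\om(Q)$ for all $\phi\in C^1_c(Q)$.
\item Suppose that some components of $F$ form a $3\times4$ matrix $\mathbb A$ with
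\EQ{\label{almost div}
 \Big|\int\mathbb A\na\phi\,d\om\Big|\le\sigma r\|\na^2\phi\|_\infty\om(Q)\qquad(\phi\in C_c^2(Q)).}
Then there is a unit vector $a\in\R^3$ such that $|\mathbb A_Q(0,\xi)|\le C_\beta\sigma|\xi|$ for all $\xi\in a^\perp$.
\end{enumerate}
Here $\na$ is the gradient on $\R^4=\R\times\R^3$.
\end{lem}

\begin{proof}
Let $\theta=\beta^{20}$, and define $m$ by $\theta^{-m}\le R<\theta^{-m-1}$. Take nested grids of half-open cubes with sides $s_i=\theta^{i-m}r_1$, $i\ge0$, and let $Q_i(z)$ be the cube of level $i$ containing $z$. We discard three sets of points.

First, $Z$ meets at most $81R^{3/2}$ cubes of level $m$. We discard those of measure at most $\theta^{13m/8}\|\om\|$. Their total measure is $o(\|\om\|)$ as $R\to\infty$. For any remaining $z\in Z$, at least $m/14$ of the indices $0\le i<m$ satisfy
\EQ{\label{thin}
 \om(Q_{i+1}(z))\ge\theta^{7/4}\om(Q_i(z)),}
as is seen by multiplying the $m$ ratios.

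Second, translate the grids by a vector uniformly distributed in a cube of level $0$. For each $z$ and $i$, the probability that $\dist(z,\p Q_i(z))<\beta s_i$ is at most $8\beta$. So we can fix the grids in such a way that the points for which this happens for more than $m/56$ indices $i<m$ have measure at most $448\beta\|\om\|$. We discard them.

Third, let $F_i(z)=F_{Q_i(z)}$, and fix $l$ with $4\theta^l\le\sigma/2$. Call a cube $Q$ of level $i$ bad if $\int_Q|F_{i+l}-F_i|^2d\om>(\sigma/2)^2\om(Q)$. Martingale differences are orthogonal, so $\sum_i\int|F_{i+l}-F_i|^2d\om\le l\|\om\|$. Hence the points lying in more than $m/56$ bad cubes have measure $O(l\sigma^{-2}m^{-1}\|\om\|)$. We discard them too.

For large $R$, every remaining $z\in Z$ has an index $i<m$ such that \eqref{thin} holds, $z$ is not near $\p Q_i(z)$, $Q_i(z)$ is not bad, and $s_i$ is not exceptional for $z$. We take the maximal cubes among the $Q_i(z)$ so obtained. They satisfy (1). To get (2), write $F-F_Q=(F-F_{i+l})+(F_{i+l}-F_i)$. The first term has mean zero on each cube of level $i+l$, where $\phi$ oscillates by at most $2\theta^lr\|\na\phi\|_\infty$. For the second term use Cauchy--Schwarz and $\|\phi\|_\infty\le r\|\na\phi\|_\infty$.

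For (3), let $s$ be the second singular value of $\mathbb A_Q$, and suppose $s>0$. There is a plane $\Xi\subset\R^4$ in which every unit vector has the form $\mathbb A_Q^Ty$ with $|y|\le1/s$. Let $0\le\phi\le1$ be a standard bump function, equal to $1$ on $B_{3\theta r}(z)$ and supported in $B_{4\theta r}(z)$. By (2) and \eqref{almost div}, the function
\[ \Xi\cap B_{\beta r/2}(0)\ni\xi\mapsto\int\phi(\cdot-\xi)\,d\om \]
has gradient at most $C_\beta\sigma(sr)^{-1}\om(Q)$. Its value at $0$ is at least $\beta^{35}\om(Q)$. If $s/\sigma$ exceeded a large constant depending on $\beta$, all its values would be at least $\beta^{35}\om(Q)/2$. But $c\beta^{-38}$ of these translates have disjoint supports in $Q$, which is impossible for small $\beta$. So $s\le C_\beta\sigma$. Finally, $\mathbb A_Q$ has norm at most $s$ on a hyperplane of $\R^4$, and this hyperplane contains a two-dimensional subspace of $\{0\}\times\R^3$.
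\end{proof}

\subsection{Proof of Theorem \ref{thm:virial}}
We first prove a version that is local in time. For an interval $I$, let $3I$ be the concentric interval of three times the length.

\begin{lem}\label{lem:local}
There is $C_*>0$ such that for every $\delta>0$ there is $C_\delta$ with the following property. Let $I$ have length $\tau\le1$, with the closure of $3I$ in the lifespan. Let $\chi\ge0$ be Lipschitz and supported in $I$, with $|\chi'|\le1/\tau$. Then
\EQ{\label{local}
 \int\chi K\,dt\le C_*\int\chi\dot L\,dt+\delta S+C_\delta,\qquad S:=\int_{3I}K\,dt.}
\end{lem}

\begin{proof}
We choose $\eta$ and $\beta$ small depending on $\delta$, and then $\sigma$ small depending on these. By \eqref{Ldot}, we may assume that $S$ is as large as we please in terms of these parameters. Put
\EQ{ r_0:=\tau S^{-15/16},\qquad r_1:=\tau S^{-7/8},\qquad R:=S^{3/4}.}

\emph{Step 1: removing the low frequencies.}
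Let $b^-:=(1-r_0^2\Delta)^{-1}b$, $b^+:=b-b^-$ and $v^-:=\p_tb^-$. Then
\EQ{\label{bpm}
 &\|b^\pm\|_{H^{1/2}}+r_0^{1/2}\|\na b^-\|_2+r_0^{-1/2}\|b^+\|_2\lec1,\\
 &\|v^-\|_2+r_0\|\na v^-\|_2\lec\|v\|_2 .}
We have $\rho\,\Pi n=b\cdot\na\rho-\na\cdot(b\rho)$. In the part $b^-\cdot\na\rho$, we substitute $\na\Pi\rho=\p_t\Pi v+\na\Pi n$, and we use $\Pi v=v^--r_0^2\Delta v^-$. This gives
\EQ{\label{w}
 n\rho&=w+\p_t(b^-\cdot\Pi v)+\na\cdot Y,\\
 w&:=g+b^+\cdot\na\rho-|v^-|^2-r_0^2|\na v^-|^2,\\
 g&:=(n-\Pi n)\rho+b^-\cdot\na(\rho-\Pi\rho)-(\Pi n)\na\cdot b^-,\\
 Y&:=b^-\Pi n-b\rho+\tfrac12r_0^2\na|v^-|^2 .}
Since $\|n-\Pi n\|_\infty+\|\na(\rho-\Pi\rho)\|_2\lec1$, we obtain from \eqref{bpm}
\EQ{\label{g}
 \int_{3I}\int|g|\,dxdt\lec1+(\tau/r_0)^{1/2}S^{1/2}\lec S^{31/32}.}
Integrating \eqref{w} in space gives $\int(q-w)dx=2E+\dot L-\p_t\LR{b^+|v}$. Hence
\EQ{\label{total}
 \iint\chi\,(q-w)\,dxdt=\int\chi\dot L\,dt+O(S^{1/2}).}
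By \eqref{momentum}, the $3\times4$ matrix $\mathbb T:=(nv,\sT(w))$ satisfies
\EQ{\label{divT}
 \na_{t,x}\cdot\mathbb T=-\p_tj+\na\big[\tfrac12\Delta\rho+\p_t(b^-\cdot\Pi v)+\na\cdot Y\big].}

\emph{Step 2: the measure and the small set.}
Let $\om$ be the measure on $3I\times\R^3$ whose density is a large absolute constant times
\EQ{
 &q+|g|+|b^+||\na\rho|+|\na_{t,x}b|^2+|\na_{t,x}b^-|^2+r_0^2|\na v^-|^2\\
 &\qquad+\sum_\mu\big(\mu^2|P_\mu b^+|^2+|\p_tP_\mu b^+|^2\big).}
Then $\|\om\|\lec S$. Let $F$ be the density of $(\mathbb T,\ \re(\na u\otimes\na\bar u),\ |b^+||\na\rho|)\,dxdt$ with respect to $\om$, so that $|F|\le1$. Let $Z:=Z_\eta(b^+)\cap(I\times\R^3)$. By \eqref{Hedberg},
\EQ{\label{offZ}
 \iint_{(I\times\R^3)\setminus Z}|b^+||\na\rho|\,dxdt\lec\eta^{1/3}S.}

Let $z=(t_0,x_0)\in Z$, with $|P_\mu b^+(z)|>\eta\mu$. Bernstein's inequality gives $|P_\mu b^+|\lec\mu(r_0\mu)^2$, so $1/\mu\le C_\eta r_0\ll\beta r_1$. It also gives $|\na P_\mu b^+|\lec\mu^2$, so $|P_\mu b^+(t_0,x)|\ge\eta\mu/2$ for $|x-x_0|\le c\eta/\mu$. For each such $x$ we apply
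\[ \mu|f(t_0)|^2\lec\int_{|t-t_0|<1/\mu}(\mu^2|f|^2+|f'|^2)\,dt \]
to $f=P_\mu b^+(\cdot,x)$. Integrating in $x$, we obtain
\EQ{\label{heavy}
 \om(B_{\beta r_1}(z))\ge c_\eta>0\qquad(z\in Z).}
Therefore a maximal $r_1$-separated subset of $Z$ has at most $C_\eta S\le R^{3/2}$ points.

\emph{Step 3: the exceptional radii.}
For $z=(t_0,x_0)\in Z$ and $0<r\le Rr_1$, let
\EQ{
 \Theta(z,r):=r^{-2}\int_{|t-t_0|<2r}\int_{|x-x_0|<2r}(\rho+|b^-|^2)\,dxdt.}
We claim that
\EQ{\label{Morrey}
 \Theta(z,r)\lec\sqrt{\log S}.}
The part with $b^-$ is $O(1)$, since $\|b^-\|_3\lec1$. As $\rho\ge0$, it remains to bound $\int\zeta\LR{\rho|\phi}dt$, where $\zeta(t)$ and $\phi(x)$ are non-negative cut-offs at scale $r$. Let $\mu=\max(1,(rS)^{-1})$. The contribution of $P_{\le\mu}\phi$ is $O(r^2)$. Indeed, if $\mu=(rS)^{-1}$ we use $\|\rho\|_3\lec K$ and $\|P_{\le\mu}\phi\|_{3/2}\lec r^3\mu$, while if $\mu=1$ we use the mass. For the rest, \eqref{Zak2} gives
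\[ \int\zeta\LR{\rho|P_{>\mu}\phi}\,dt=\int\zeta\LR{n|P_{>\mu}\phi}+\zeta''\LR{n|D^{-2}P_{>\mu}\phi}\,dt .\]
Here $\|\phi\|_{H^{1/2}}\lec r$, and $\|D^{-2}P_{>\mu}\phi\|_{H^{1/2}}\lec r^3\sqrt{\log S}$ because $r\mu\ge1/S$. This proves \eqref{Morrey}.

Call $r\in2^{\mathbb Z}r_1\cap[r_1,Rr_1]$ exceptional for $z$ if $\Theta(z,r)>\sigma^3\om(B_{\beta r}(z))$. Let $r_*$ be the largest exceptional radius, if there is one. Then $\om(B_{\beta r_*}(z))\lec\sigma^{-3}\sqrt{\log S}$. Hardy's inequality on a ball, applied to $u$ and $b^-$ at each time, gives
\[ \sum_{r\in2^{\mathbb Z}r_1,\ r\le\beta r_*/4}\Theta(z,r)\lec\om(B_{\beta r_*}(z))+\Theta(z,\beta r_*/4)\lec\sigma^{-3}\sqrt{\log S}.\]
By \eqref{heavy}, each exceptional radius has $\Theta(z,r)\ge\sigma^3c_\eta$. So their number is at most $C_{\eta,\beta,\sigma}\sqrt{\log S}\le(\log R)^{2/3}$, and Lemma \ref{lem:cubes} applies.

\emph{Step 4: the estimate on one cube.}
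Let $Q$ be one of the resulting cubes, with its $r$ and $z$. Then $r\le\tau S^{-1/8}$, so $Q\subset3I\times\R^3$, and $\Theta:=\Theta(z,r)\le\sigma^3\om(Q)$. On each time slice of $Q$ we have
\[ \int|b|\rho\,dx\lec\|u\|_{L^2}\|u\|_{L^6}\lec\|u\|_{L^2}\big(\|\na u\|_{L^2}+r^{-1}\|u\|_{L^2}\big), \]
with all norms taken over the slice. Together with Cauchy--Schwarz, this gives
\[ \frac1r\int_Q\big(|j|+|\na\rho|+|b^-||\Pi v|+|Y|\big)\lec\Theta^{1/2}\om(Q)^{1/2}+\Theta+\frac{r_0}{r}\om(Q)\ll\sigma\om(Q).\]
By \eqref{divT} and $r\le1$, the density of $\mathbb T$ satisfies \eqref{almost div}. Property (3) and \eqref{trace} now give a unit vector $a$ with
\EQ{\label{cube1}
 \int_Q|a\cdot\na u|^2\le\int_Q(q-w)+C_\beta\sigma\om(Q).}

One derivative suffices to control the potential energy, because of the anisotropic Sobolev inequality $\|f\|_6\lec\|a\cdot\na f\|_2^{1/3}\|\na f\|_2^{2/3}$. Let $\phi$ be the bump function at $z$ from the proof of Lemma \ref{lem:cubes}. Using $\int\phi^2|b^+||\na\rho|dx\lec\|\phi u\|_6\|\phi\na u\|_2$ and Young's inequality, we find
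\[ \iint\phi^2\big(|b^+||\na\rho|-\tfrac12|\na u|^2-C_3|a\cdot\na u|^2\big)\,dxdt\le C_\beta\Theta, \]
where $C_3$ depends only on $A$. By (1) we have $\int\phi^2d\om\ge\beta^{35}\om(Q)$. Hence (2), applied to $\phi^2$, turns the last inequality into
\EQ{\label{cube2}
 \int_Q|b^+||\na\rho|\le\tfrac12\int_Q|\na u|^2+C_3\int_Q|a\cdot\na u|^2+C_\beta\sigma\om(Q).}
Since $w\le|g|+|b^+||\na\rho|$, the estimates \eqref{cube1} and \eqref{cube2} imply, with $C_*:=2+2C_3$,
\EQ{\label{cube3}
 \int_Qq\le C_*\int_Q(q-w)+2\int_Q|g|+C_\beta\sigma\om(Q).}

\emph{Step 5: summation.}
The weight $\chi$ oscillates by at most $S^{-1/8}$ on each cube, so it can be inserted in \eqref{cube3} at a total cost $O(S^{7/8})$. Outside the cubes we use $q\le C_*(q-w+|g|+|b^+||\na\rho|)$, together with \eqref{offZ} and $\om(Z\setminus\bigcup Q)\lec\beta S$. By \eqref{g} and \eqref{total},
\[ \int\chi K\,dt\le C_*\int\chi\dot L\,dt+C\big(\eta^{1/3}+\beta+C_\beta\sigma+S^{-1/32}\big)S. \]
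This gives \eqref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:virial}]
Take a Whitney partition of unity $\{\zeta_i\}$ on the interior of $I$. Thus $\zeta_i$ is supported in an interval $I_i$, $|\zeta_i'|\lec|I_i|^{-1}$, the intervals $3I_i\subset I$ have bounded overlap, and $d\sim|I_i|$ on $3I_i$. By assumption, $\chi$ is comparable on $3I_i$ to a constant $\chi_i$. Lemma \ref{lem:local}, applied to a multiple of $\chi\zeta_i$, gives
\[ \int\chi\zeta_iK\,dt\le C_*\int\chi\zeta_i\dot L\,dt+C\chi_i\Big(\delta\int_{3I_i}K\,dt+C_\delta\Big). \]
We sum over $i$, and absorb $C\delta\int\chi K\,dt<\infty$ into the left side by fixing $\delta$ small.
\end{proof}

\section{Reduction to the self-similar rate}\label{sec:rate}

We now turn the virial estimate into bounds at each time.

\begin{thm}[A priori bounds]\label{thm:rate}
Assume \eqref{A}.
\begin{enumerate}
\item If $T_+=\infty$, then the bound stated in Theorem \ref{thm:main} holds.
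\item If $T_+<\infty$, translate time so that the blow-up occurs at $t=0$. Then $b(t)$ converges in $L^2$ as $t\uparrow0$ to some $b_*\in H^{1/2}$, and for all $t<0$ near $0$,
\EQ{\label{rate}
 \frac{\|b(t)-b_*\|_2^2}{|t|}+|t|\,\|(n,v)(t)\|_2^2+\int_{2t}^t\|\na u\|_2^2\,ds\lec1.}
\end{enumerate}
In the second case the constant may depend on the solution.
\end{thm}

We pass from time averages to pointwise bounds by a modified energy.

\begin{lem}\label{lem:Gronwall}
There is an absolute constant $C$ such that every solution satisfies, for $s\le t$,
\EQ{ \|(n,v)(t)\|_2^2\le C(1+K(s))\exp\Big(C\int_s^t\|\na u\|_2^2\,dt'\Big).}
\end{lem}

\begin{proof}
By approximation we may assume that the solution is smooth. Let $\cH:=-\Delta-n$. Consider times at which $\|(n,v)\|_2^2\le\Lambda$, and let $\kappa$ be a large fixed multiple of $\Lambda^2$. By the Gagliardo--Nirenberg inequality, $\cH+\kappa\ge\frac12(\kappa-\Delta)$. Let $\cR:=(\cH+\kappa)^{-1}$ and
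\[ G_\Lambda:=\LR{\cR\cH u|\cH u}+\tfrac12\|(n,v)\|_2^2=\kappa^2\LR{\cR u|u}-\kappa M+2E .\]
The term $\LR{\cR\cH u|\cH u}$ is non-negative and decreasing in $\kappa$. It is $O(\|\na u\|_2^2)$, because $\|(\kappa-\Delta)^{-1/2}(nu)\|_2\lec\kappa^{-1/4}\|n\|_2\|u\|_6$. It follows that $f:=\kappa\cR u=u-\cR\cH u$ satisfies $\|\na f\|_2\lec\|\na u\|_2$. Also $f=(\kappa-\Delta)^{-1}(\kappa u+nf)$, so
\[ \|f\|_\infty\lec\kappa^{1/4}\|u\|_6+\kappa^{-1/4}\|n\|_2\|f\|_\infty ,\]
and the last term can be absorbed. Since $i\p_tu=-\cH u$,
\[ |\dot G_\Lambda|=\big|\LR{\p_tn\,|\,|f|^2}\big|=\big|\LR{v\,|\,\na|f|^2}\big|\lec\Lambda\|\na u\|_2^2 .\]
Start with $\Lambda=C(1+K(s))$, so that $G_\Lambda(s)\le\Lambda/8$. As long as $G_\Lambda\le\Lambda/4$, we have $\|(n,v)\|_2^2\le\Lambda/2$. For $G_\Lambda$ to reach $\Lambda/4$, the integral $\int\|\na u\|_2^2dt$ must increase by an absolute constant. At that time $G_{2\Lambda}\le2\Lambda/8$, so we double $\Lambda$ and repeat.
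\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
(1) By the local theory, the solution exists with controlled norm on $[-t_*,t_*]$, where $t_*\le1$ depends only on the norm of the data. After enlarging $A$, we can apply Theorem \ref{thm:virial} with $\chi=d$ to every interval of length $t_*$ in $[-t_*,\infty)$. By \eqref{Ldot} and two integrations by parts, $\int\chi\dot L\,dt\lec\sup\|b\|_2^2\lec1$. So the integral of $K$ over the middle half of the interval is bounded. Lemma \ref{lem:Gronwall}, started from a time at which $K$ is at most its average, then bounds $\|(n,v)(t)\|_2$. Finally, $\|\na u\|_2^2\le2E+C\|n\|_2M^{1/4}\|\na u\|_2^{3/2}$ bounds $\|\na u\|_2$.

(2) Fix $T_0\le1$ such that the solution is defined on $[-T_0,0)$. For each $\mu$, the wave energy estimate and $\|P_{\le\mu}\na\rho\|_2\le C_\mu M$ show that $P_{\le\mu}v$ is bounded in $L^2$. So $P_{\le\mu}b$ is Lipschitz in $L^2$. As $b$ is bounded in $H^{1/2}$, it has a limit $b_*$ as stated. Splitting $b_*$ at a high frequency, we obtain for every $\delta>0$
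\EQ{\label{bstar}
 \sup_{s\ge0}|\LR{e^{-sD}b_*|\na\rho}|\le\delta\|\na u\|_2^2+C_\delta .}
Let $J:=\frac12\|b-b_*\|_2^2$, so that $L=\dot J+\LR{b_*|v}$. Let $0<2\e\le\tau\le T_0/4$, and let $\alpha>0$ be small. We apply Theorem \ref{thm:virial} on $[-T_0,-\e]$ with
\[ \chi(t):=\min\Big(1,\frac{2(T_0+t)}{T_0}\Big)\min\Big(\frac{|t|-\e}{\tau-\e},\Big(\frac{\tau}{|t|}\Big)^\alpha\Big). \]
For this weight $\int\chi/d\,dt\lec1/\alpha$. We estimate the two parts of $\int\chi\dot L\,dt=-\int\chi'\dot J\,dt-\int\chi'\LR{b_*|v}dt$.

Let $\tilde b(t):=e^{-d(t)D}b_*$. Then $\|b_*-\tilde b\|_2\lec d^{1/2}$ and $\|\na_{t,x}\tilde b\|_2\lec d^{-1/2}$. By \eqref{Zak} and \eqref{bstar},
\EQ{\label{part1}
 -\int\chi'\LR{b_*|v}dt&=-\int\chi'\LR{b_*-\tilde b|v}dt\\
 &\quad+\int\chi\big(\LR{\p_t\tilde b|v}+\LR{\na\cdot\tilde b|n}+\LR{\tilde b|\na\rho}\big)dt\\
 &\le2\delta\int\chi K\,dt+C_\delta\int\frac\chi d\,dt.}
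In the other part we integrate by parts once more. The corner of $\chi$ at $-\tau$ has the favourable sign, and
\EQ{\label{part2}
 -\int\chi'\dot J\,dt\le\frac{J(-\e)}{\tau-\e}-\frac{J(-\tau)}{\tau}+2\alpha\int_{-T_0/2}^{-\tau}\frac{\chi J}{t^2}\,dt+C.}
Since $|\p_t\sqrt{2J}|\le\|v\|_2$, Hardy's inequality gives
\[ \int_{-T_0/2}^{-\tau}\frac{\chi J}{t^2}\,dt\le\frac{2J(-\tau)}{\tau}+4\int\chi K\,dt .\]
Fix $\alpha$ and $\delta$ small in terms of $C_1$. Then \eqref{virial}, \eqref{part1} and \eqref{part2} yield
\[ \int\chi K\,dt+\frac{J(-\tau)}\tau\lec1+\frac{J(-\e)}{\tau}. \]
Letting $\e\to0$, we obtain $\int_{-2\tau}^{-\tau}K\,dt+J(-\tau)/\tau\lec1$. In particular $K(s)\lec1/\tau$ for some $s\in(-2\tau,-\tau)$, and Lemma \ref{lem:Gronwall} gives the remaining part of \eqref{rate}.
\end{proof}

\section{Adiabatic limits}\label{sec:limit}

In this section we assume \eqref{A} and $T_+<\infty$, with time translated as in Theorem \ref{thm:rate}. We study the limits of the solution under \eqref{scaling}. As $u$ oscillates rapidly in time, we take the limit of $u\otimes\bar u\,dt$ instead of $u$.

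A \emph{state} is a non-negative operator $\gamma$ on $\dot H^1(\R^3;\C)$ with trace one. We write it as $\gamma=\sum_if_i\otimes\bar f_i$ with $\sum_i\|\na f_i\|_2^2=1$. The sum over $i$ of a bounded quadratic form in $f_i$ depends only on $\gamma$. In particular so does the density $\rho=\sum_i|f_i|^2$. We say that $\gamma$ \emph{commutes} with $\cH=-\Delta-n$ if
\EQ{\label{commute}
 \sum_i(f_i,\cH\phi)\overline{(f_i,\phi')}=\sum_i(f_i,\phi)\overline{(f_i,\cH\phi')}\qquad(\phi,\phi'\in C_c^\infty).}
Fix $C_0$ large compared with $A^2$ and with the constant in \eqref{rate}.

\begin{defn}[Adiabatic solutions and clusters]\label{def:ad}
An \emph{adiabatic solution} consists of a real curl-free field $b\in C((-\infty,0);L^2)$, a Radon measure $\nu\ge0$ on $(-\infty,0)$, and a measurable family of states $\gamma(t)$, such that, with $n:=-\na\cdot b$ and $v:=\p_tb$:
\begin{enumerate}
\item $(\p_t^2-\Delta)b=\na\rho\,\nu$ as distributions, where $\rho(t)$ is the density of $\gamma(t)$;
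\item $\gamma(t)$ commutes with $-\Delta-n(t)$ for $\nu$-a.e.\ $t$;
\item for $t<0$ (almost everywhere in the first inequality),
\EQ{\label{bounds}
 |t|^{-1}\|b(t)\|_2^2+|t|\,\|(n,v)(t)\|_2^2\le C_0,\qquad\nu((2t,t))\le C_0.}
\end{enumerate}
Its \emph{energy} is the following signed measure in time:
\EQ{\label{e}
 e:=\tfrac12\|(n,v)\|_2^2\,dt+\big(1-\LR{b|\na\rho}\big)\,\nu .}
A \emph{cluster} is a non-empty finite family of adiabatic solutions, each with $b\ne0$, such that the bounds \eqref{bounds} hold for the sums over the family, and the sum of the energies is a non-positive measure.
\end{defn}

These notions are invariant under spatial translations and under the scaling $b\mapsto\ell b(\ell t,\ell x)$, $f_i\mapsto\ell^{1/2}f_i(\ell t,\ell x)$, $\nu\mapsto\nu(\ell\,\cdot)$. We use dyadic $\ell$, so that concentration sets are rescaled accordingly. By \eqref{bounds}, $n(t)\in L^2$ for every $t$, and $b$ is continuous in $\dot H^{1/2}$ with $\|b\|_{\dot H^{1/2}}^2\le C_0$. Using \eqref{Hedberg}, we fix $\eta>0$ such that
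\EQ{\label{small}
 \int_{\R^3\setminus Z_\eta(h)}|h|\,|\na|f|^2|\,dx\le\tfrac14\|\na f\|_2^2\qquad\text{whenever }\|h\|_{\dot H^{1/2}}^2\le C_0,}
and we write $Z(b):=Z_\eta(b)$. The result of this section is the following.

\begin{thm}[A cluster inside a cone]\label{thm:cluster}
There are a cluster and $\Lambda\ge1$ such that every member satisfies $Z(b)\subset\{|x|\le\Lambda|t|\}$.
\end{thm}

\subsection{Commuting states}
Koch and Tataru \cite{KT} proved that $-\Delta-W$ has no positive eigenvalue on $L^2(\R^d)$ if $d\ge2$ and $W\in L^{(d+1)/2}(\R^d)$. We use this with $d=3$ and $W=n\in L^2$.

\begin{lem}\label{lem:spectral}
Let $b\in H^1$ be real and $n=-\na\cdot b$. A state commuting with $\cH$ can be written as $\sum_i\psi_i\otimes\bar\psi_i$, where $\psi_i\in\dot H^1$, $\cH\psi_i=\lambda_i\psi_i$ and $\lambda_i\le0$. In particular $\LR{b|\na\rho}\ge1$.
\end{lem}

\begin{proof}
Since $b\in L^3$, the operator $\cH$ is bounded from $\dot H^1$ to $\dot H^{-1}$. Define the Hilbert--Schmidt operator $\Gamma:\dot H^{-1}\to\ell^2$ by $\Gamma\phi=((\phi,f_i))_i$. By density, \eqref{commute} gives
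\EQ{\label{Gamma}
 (\Gamma\cH\phi,\Gamma\phi')_{\ell^2}=(\Gamma\phi,\Gamma\cH\phi')_{\ell^2}\qquad(\phi,\phi'\in H^1\cap\dot H^{-1}).}
Let $\cR=(\cH+\kappa)^{-1}:L^2\to H^2$, with $\kappa$ large. Then $\cH\cR=1-\kappa\cR$ maps $L^2$ into $L^2\cap\dot H^{-1}$. Hence $\cR$ maps $L^2\cap\dot H^{-1}$ into $H^2\cap\dot H^{-1}$. Applying \eqref{Gamma} to $\cR\phi$ and $\cR\phi'$, we get $(\Gamma\cR\phi,\Gamma\phi')_{\ell^2}=(\Gamma\phi,\Gamma\cR\phi')_{\ell^2}$ on $L^2\cap\dot H^{-1}$. So the compact operator $G:=(\Gamma\cH\cR)^*\Gamma\cH\cR$ on $L^2$ commutes with $\cR$.

It follows that $(\ker G)^\perp$ has an orthonormal basis $\{\phi_m\}$ of joint eigenfunctions of $G$ and $\cH$. Their eigenvalues $\lambda_m$ for $\cH$ are non-zero, and therefore negative by \cite{KT}. In particular $\phi_m\in H^2\cap\dot H^{-1}$. The vectors $\Gamma\phi_m$ are orthogonal and span the closure of the range of $\Gamma\cH\cR$. Normalize them and complete them to an orthonormal basis of $\ell^2$.

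For each vector $y$ of this basis let $\psi_y=\sum_iy_if_i$. Then $(\phi,\psi_y)=(\Gamma\phi,y)_{\ell^2}$, and the state equals $\sum_y\psi_y\otimes\bar\psi_y$. If $y$ is a multiple of $\Gamma\phi_m$, then \eqref{Gamma} gives $\cH\psi_y=\lambda_m\psi_y$. Otherwise $y$ is orthogonal to $\Gamma\cH\phi=\Gamma\cH\cR(\cH+\kappa)\phi$ for all $\phi\in C_c^\infty$, and so $\cH\psi_y=0$.

If $\lambda_i<0$, then $\psi_i\in\dot H^1\cap\dot H^{-1}\subset L^2$. So in all cases we can pair the equation with $\psi_i$, which gives $\|\na\psi_i\|_2^2\le\LR{b\,|\,\na|\psi_i|^2}$. Summing over $i$ proves the last claim.
\end{proof}

\subsection{Compactness}
We consider two kinds of sequences. The first kind consists of adiabatic solutions. The second kind consists of rescalings of our blow-up solution. Here $\ell_k\to0$ is dyadic, $(u_k,n_k,v_k)$ is given by \eqref{scaling}, and
\[ b_k(t,x):=\ell_k\big(b(\ell_kt,\ell_kx)-b_*(\ell_kx)\big),\qquad\gamma_k\nu_k:=u_k\otimes\bar u_k\,dt, \]
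so that $\nu_k=\|\na u_k\|_2^2\,dt$. By \eqref{rate}, these satisfy \eqref{bounds} on intervals exhausting $(-\infty,0)$. They also satisfy $\|b_k\|_{\dot H^{1/2}}^2\le C_0$ and $\|\p_tb_k\|_2\le\|v_k\|_2$. Since $\|P_{>1/\ell_k}b_*\|_{\dot H^{1/2}}\to0$, both kinds obey
\EQ{\label{freq}
 \|P_{\le\mu}b_k(t)\|_{\dot H^{1/2}}\lec(\mu|t|)^{1/2},\qquad\|P_{>\mu}b_k(t)\|_{\dot H^{1/2}}\lec(\mu|t|)^{-1/2}+o(1),}
where $o(1)\to0$ as $k\to\infty$, uniformly in $t$ and in $\mu\ge1$.

\begin{lem}\label{lem:compact}
Take a sequence of either kind, and translate its terms arbitrarily in space. Then a subsequence converges to an adiabatic solution in the following sense: $b_k\to b$ in $C_{loc}((-\infty,0);L^3_{loc})$, $P_\mu b_k\to P_\mu b$ locally uniformly, $(n_k,v_k)\to(n,v)$ weakly, and $\gamma_k\nu_k\to\gamma\nu$ when tested against continuous, compactly supported families of compact forms on $\dot H^1$.

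Every point of $Z(b)$ lies in $Z(b_k)$ for large $k$. Conversely, if for some $\eta'>0$ all the sets $Z_{\eta'}(b_k)$ meet a fixed compact subset of $(-\infty,0)\times\R^3$, then $b\ne0$.
\end{lem}

\begin{proof}
The convergence of $b_k$ follows from \eqref{bounds}, \eqref{freq} and the Arzel\`a--Ascoli theorem. So do the last two assertions, because \eqref{freq} confines the concentrating frequencies to a finite set. For $\gamma_k\nu_k$ we use weak-$*$ compactness. The trace class is the dual of the space of compact operators and is separable, so the limit has a density $\gamma(t)$ with respect to its trace $\nu$.

For the second kind, $v_k-\p_tb_k$ and $n_k+\na\cdot b_k$ are the rescalings of $v-\Pi v$ and $n-\Pi n-\na\cdot b_*$. They tend to zero in $H^{-1}_{loc}$, uniformly in time and in the translations. Thus $n_k\to n$ in $C_{loc}((-\infty,0);H^{-1}_{loc})$ in both cases. The bounds \eqref{bounds} pass to the limit. So does the wave equation, since $f\mapsto\int\phi|f|^2dx$ is a compact form for $\phi\in C_c^\infty$.

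For $\phi\in C_c^\infty$ we have $\cH_k\phi\to\cH\phi$ in $\dot H^{-1}$, locally uniformly in time. Hence the difference of the two sides of \eqref{commute}, multiplied by $\nu_k$, converges as a distribution in time to the same expression for the limit. For the first kind it is zero. For the second kind it equals $-i\ell_k\p_t[(u_k,\phi)\overline{(u_k,\phi')}]$, which tends to zero. Taking a countable dense set of pairs $\phi,\phi'$, we obtain \eqref{commute} for $\nu$-a.e.\ $t$.
\end{proof}

Concentration in an adiabatic solution can always be traced back in time.

\begin{lem}\label{lem:past}
There are constants $\Lambda_0$ and $m_0$ such that the following hold for adiabatic solutions.
\begin{enumerate}
\item If $Z(b)\cap\{t<t_1\}$ is empty for some $t_1<0$, then $b=0$.
\item If $b\ne0$, then for all large $\tau$ there is $(t,x)\in Z(b)$ with $\tau\le|t|\le\Lambda_0\tau$ and $|x|\le2\Lambda_0|t|$.
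\item A family for which the sums satisfy \eqref{bounds} has at most $m_0$ members with $b\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{small} and Lemma \ref{lem:spectral}, $\nu$ vanishes on $(-\infty,t_1)$. There $b$ is a free wave, and its energy is zero by \eqref{bounds} as $t\to-\infty$. So $b=0$ on $(-\infty,t_1]$. By continuity in $\dot H^{1/2}$, the hypothesis then holds with a larger $t_1$. Hence the supremum of the admissible $t_1$ is $0$.

(2) We claim that, for a suitable $\Lambda_0$, every $(t,x)\in Z(b)$ has a predecessor $(t',x')\in Z(b)$ with
\[ 2|t|\le|t'|\le\Lambda_0|t|,\qquad|x'-x|\le\Lambda_0|t| .\]
Otherwise there are counterexamples with $\Lambda_0=k$, which we normalize so that $x=0$ and $1\le|t|<2$. By Lemma \ref{lem:compact} they have a limit with $b\ne0$ and $Z(b)\cap\{t<-4\}$ empty, contradicting (1). Now start from any point of $Z(b)$, which is non-empty by (1), and take successive predecessors.

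(3) At the point given by (2), the concentrating frequency satisfies $\mu|t|\sim1$ by \eqref{freq}. So Bernstein's inequality gives $\|b(t)\|_2^2\gtrsim|t|$. Since $\|\p_tb\|_2\lec|t|^{-1/2}$, it follows that $\int_{-2\Lambda_0\tau}^{-\tau}t^{-2}\|b\|_2^2\,dt\gtrsim1$ for all large $\tau$. The sum of these integrals over the family is at most $C_0\log(2\Lambda_0)$.
\end{proof}

In the next lemma we regard the members of a cluster as living on separate copies of $\R^3$, at infinite distance from each other.

\begin{lem}\label{lem:complete}
Take either a sequence of the second kind or a sequence of clusters. Suppose that $x_k^1,\dots,x_k^m$, with $m\ge1$, are centers whose mutual distances tend to infinity, and that the translates by each of them converge to a limit with $b\ne0$. Then these limits are among the members of a cluster.
\end{lem}

\begin{proof}
Passing to subsequences, we add further centers with the same properties for as long as possible. The sums over the limits satisfy \eqref{bounds}, by weak lower semicontinuity on disjoint balls. For $\nu$, this uses the fact that $\int_{B_R}|\na f|^2dx$ is an increasing limit of compact forms. By Lemma \ref{lem:past}(3), the process stops.

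It remains to prove the energy inequality. Let $e_k$ be given by \eqref{e}, summed over the members in the case of clusters. Let $0\le\zeta\in C_c((-\infty,0))$. Then
\EQ{\label{ek}
 \limsup_{k\to\infty}\int\zeta\,de_k\le0 .}
For clusters this is part of the definition. For the second kind, the density of $e_k$ at time $t$ is the value at time $\ell_kt$ of
\[ \ell_k\big(2E+\LR{n-\Pi n|\rho}+\LR{b_*|\na\rho}\big). \]
By \eqref{bstar}, this is at most $C_\delta\ell_k+\delta\|\na u_k(t)\|_2^2$ for every $\delta>0$, which gives \eqref{ek}.

Let $\eta'>0$. For $R$ and $k$ large, the part of $Z_{\eta'}(b_k)$ over the support of $\zeta$ lies in the balls $B_R(x_k^j)$, since otherwise Lemma \ref{lem:compact} would give one more center. By \eqref{Hedberg}, the region outside these balls contributes $O(\eta'^{1/3})$ to $\int\zeta\LR{b_k|\na\rho_k}d\nu_k$. The contribution of each ball converges, because the form $f\mapsto\int_{B_R}b\cdot\na|f|^2dx$ is compact and depends continuously on $b\in L^3(B_R)$. The other terms of $e_k$ are lower semicontinuous, as above. Letting $k\to\infty$, then $R\to\infty$, and then $\eta'\to0$, we obtain $\sum_j\int\zeta\,de^j\le0$.
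\end{proof}

\subsection{Proof of Theorem \ref{thm:cluster}}
For the blow-up solution, $Z(b-b_*)$ contains points $(t_k,x_k)$ with $t_k\uparrow0$. Otherwise \eqref{small} and \eqref{bstar} would give $\int n\rho\,dx\le\frac12\|\na u\|_2^2+C$ near $t=0$, and $K$ would be bounded. Rescale with $\ell_k\sim|t_k|$ and take $x_k/\ell_k$ as a center. By Lemmas \ref{lem:compact} and \ref{lem:complete}, clusters exist. By Lemma \ref{lem:past}(3), there is one with the largest possible number $m$ of members.

Rescale this cluster by any dyadic sequence $\ell_k\to\infty$. By Lemmas \ref{lem:past}(2) and \ref{lem:compact}, along a subsequence each of the $m$ members has a non-zero limit centered at its origin. Suppose that some member had points $(t_k,x_k)\in Z(b)$ with $t_k\to-\infty$ and $|x_k|/|t_k|\to\infty$. With $\ell_k\sim|t_k|$, the points $x_k/\ell_k$ would be an additional center, and Lemma \ref{lem:complete} would give a cluster with more than $m$ members. Hence there is $\Lambda\ge1$ such that all members satisfy
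\[ Z(b)\cap\{t\le-\Lambda\}\subset\{|x|\le\Lambda|t|\}. \]
By Lemma \ref{lem:complete} and the maximality of $m$, the $m$ limits centered at the origins form a cluster. By Lemma \ref{lem:compact}, their concentration sets lie in the cone for all $t<0$. \qed

\section{Non-existence of the limits}\label{sec:proof}

We finish with a virial argument around the vertex of the cone.

\begin{lem}\label{lem:Liouville}
Let $(b,\gamma,\nu)$ be an adiabatic solution with $Z(b)\subset\{|x|\le\Lambda|t|\}$. Then there is a constant $C$ such that
\EQ{\label{final virial}
 \nu((-R,-r])\le3e((-R,-r])+C\qquad(0<r<R).}
Moreover, if $\nu$ is a finite measure, then $b=0$.
\end{lem}

\begin{proof}
\emph{Step 1: decay of the eigenfunctions.}
We use the method of Agmon \cite{Ag}. Fix $t$, and let $\psi\in\dot H^1$ solve $\cH\psi=\lambda\psi$ with $\lambda\le0$. By \eqref{small}, we have $\int_{|x|>\Lambda|t|}|b||\na|f|^2|dx\le\frac14\|\na f\|_2^2$. We use only this and \eqref{bounds}, so we may rescale to $|t|=1$. For $\Lambda'>\Lambda$ let
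\[ W:=\min(\max(|x|,\Lambda),\Lambda')^{1/3},\qquad f:=W\psi .\]
Pair the equation with $W^2\psi$. Since $|\na W|\le W/(3|x|)$ and $W$ is constant on $B_\Lambda(0)$, Hardy's inequality gives
\[ \|\na f\|_2^2\le\LR{b\,|\,\na|f|^2}+\|\psi\na W\|_2^2\le\big(\tfrac14+\tfrac49\big)\|\na f\|_2^2+C\|\na\psi\|_2^2 .\]
So $\|\na f\|_2\lec\|\na\psi\|_2$, uniformly in $\Lambda'$.

For $\kappa\ge1$ we have $\psi=(\kappa-\lambda-\Delta)^{-1}((n+\kappa)\psi)$, and hence
\[ |\psi|\le(\kappa-\Delta)^{-1}\big((|n|+\kappa)|\psi|\big). \]
Starting from $\psi\in L^6$, this gives $\psi\in L^{12}$ and then $\psi\in L^\infty$. As $W(x)\le W(y)(1+|x-y|)$, it also gives
\[ \|f\|_\infty\le C\kappa^{-1/4}\|n\|_2\|f\|_\infty+C_\kappa\|f\|_6 .\]
Fixing $\kappa$ large, we get $\|f\|_\infty\lec\|\na\psi\|_2$.

Now let $\Lambda'\to\infty$, undo the scaling, and sum over the eigenfunctions given by Lemma \ref{lem:spectral}. For $\nu$-a.e.\ $t$ and all $r>0$, with all norms taken over $\{|x|>r\}$, we obtain
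\EQ{\label{decay}
 &\sum_i\Big(\|\na\psi_i\|_{L^2}^2+\big\||x|^{-1}\psi_i\big\|_{L^2}^2+\|\psi_i\|_{L^6}^2\Big)+|t|^{1/2}\|\na\rho\|_{L^2}\\
 &\qquad\lec\min(1,|t|/r)^{2/3}.}

\emph{Step 2: the wave away from the vertex.}
By \eqref{decay}, the source $\na\rho\,\nu$ is a locally finite $L^2$-valued measure. So $n$ is continuous in $L^2$, and we may take $v$ to be right-continuous in $L^2$. By \eqref{bounds} and \eqref{decay},
\[ \int_{(-r,0)}\|\na\rho\|_{L^2(|x|>r)}\,d\nu\lec r^{-2/3}\int_{(-r,0)}|t|^{1/6}\,d\nu\lec r^{-1/2}. \]
By the energy estimate from time $-r$ and the finite speed of propagation,
\EQ{\label{ext}
 \sup_{-r\le t<0}\|(n,v)(t)\|_{L^2(|x|>2r)}\lec r^{-1/2},}
and $(n,v)(t)$ converges in $L^2(|x|>2r)$ as $t\uparrow0$. Since $\|b(t)\|_2\to0$, the limit of $n$ is zero. Hence
\EQ{\label{p0}
 nv\to0\quad\text{in }L^1(|x|>2r)\quad\text{as }t\uparrow0 .}

\emph{Step 3: the virial identity.}
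For a smooth vector field $X$, define a measure in time by
\EQ{
 \cV(X):={}&\Big(\int\na X:(v\otimes v)+\tfrac12(n^2-|v|^2)\na\cdot X\,dx\Big)dt\\
 &+\Big(\int2\na X:\re\sum_i\na\psi_i\otimes\na\bar\psi_i\\
 &\qquad\qquad-b\cdot\na(\rho\,\na\cdot X)-\tfrac12\rho\,\Delta\na\cdot X\,dx\Big)\nu .}
For $X\in C_c^\infty$ we have
\EQ{\label{V}
 \p_t\int X\cdot nv\,dx=\cV(X).}
Indeed, mollifying the wave equation in space and using the continuity of $n$, we get
\[ \p_t(nv)+\na\cdot(v\otimes v)+\tfrac12\na(n^2-|v|^2)=n\na\rho\,\nu ,\]
while each $\psi=\psi_i$ belongs to $H^2_{loc}$ and satisfies
\[ n\na|\psi|^2=\na(n|\psi|^2)+\tfrac12\na\Delta|\psi|^2-2\na\cdot\re(\na\psi\otimes\na\bar\psi). \]

Suppose that $X$ vanishes for $|x|\le2r$ and that $|\na^mX|\lec|x|^{1-m}$ for $m=1,2,3$. Then \eqref{decay}, \eqref{ext} and $\|b\|_3\lec1$ give
\EQ{\label{Vext}
 |\cV(X)|((-r,0))\lec1 .}
Let $X_r:=x\,\phi(x/r)$, where $\phi\in C_c^\infty$ equals $1$ on $B_2(0)$, and let $V(t,r):=\int X_r\cdot nv(t)\,dx$. By \eqref{bounds}, $V(-r,r)=O(1)$ for all $r>0$. By \eqref{V}, \eqref{p0} and \eqref{Vext}, applied to $X_R-X_r$,
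\[ V(-r,R)-V(-r,r)=-\cV(X_R-X_r)((-r,0))=O(1). \]
Applying \eqref{Vext} to $x-X_R$, with $R$ in place of $r$, we conclude that
\[ \cV(x)((-R,-r])=V(-r,R)-V(-R,R)+O(1)=O(1). \]
On the other hand, the definitions give
\[ \cV(x)=3e-\nu-2\|v\|_2^2\,dt .\]
This proves \eqref{final virial}.

Finally, suppose that $\nu$ is finite. The energy estimate from $t=-\infty$ and \eqref{decay} give $\|n(t)\|_2\lec|t|^{-1/2}\nu((-\infty,t])$. So $\|b(t)\|_{\dot H^{1/2}}^2\le\|b(t)\|_2\|n(t)\|_2\to0$ as $t\to-\infty$. Thus $Z(b)$ has no points at early times, and $b=0$ by Lemma \ref{lem:past}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:rate}(1), it suffices to show that $T_+=\infty$. If not, Theorem \ref{thm:cluster} gives a cluster whose members satisfy the hypothesis of Lemma \ref{lem:Liouville}. We sum \eqref{final virial} over the members. The total energy is non-positive, so each $\nu$ is finite. Then each member has $b=0$, contrary to the definition of a cluster.
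\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If the conclusion fails, then \eqref{A} holds, and by Theorem \ref{thm:main} the solution is global and bounded in the energy space. It remains to show that such a solution has $E\ge0$. For this we apply Lemma \ref{lem:cubes} at large scales.

Let $\tau$ be large. Let $\om$ be a constant multiple of $(q+\rho+|n|\rho)\,dxdt$ on the slab $[0,\tau]\times\R^3$, so that $\|\om\|\lec\tau$, and let $F$ be the density of $(j+nv,\sT(n\rho))\,dxdt$ with respect to $\om$. For small $\eta>0$, let $Z$ be the set of points $(t,x)$ in the slab with $\int_{B_1(x)}\rho(t,y)\,dy\ge\eta$. The Gagliardo--Nirenberg inequality on small cubes shows that, at each time, the integral of $|u|^4$ outside $Z$ is $O(\eta^{1/2})$. So the integral of $|n|\rho$ over the rest of the slab is $O(\eta^{1/4}\tau)$. By the local conservation of mass, $\om(B_3(z))\gtrsim\eta^2$ for $z\in Z$. So $Z$ is covered by $C_\eta\tau$ unit balls.

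We apply Lemma \ref{lem:cubes} with $r_1=\tau^{1/8}$, $R=\tau^{3/4}$ and no exceptional radii. The cubes that are not contained in the slab have total measure $O(\tau^{7/8})$. On each of the others, \eqref{momentum} implies \eqref{almost div}, because $\int_Q|\na\rho|\lec\om(Q)$ and $r\ge\tau^{1/8}$. By \eqref{trace}, these cubes satisfy $\int_Q(q-n\rho)\ge-C_\beta\sigma\om(Q)$. Altogether,
\[ 2E\tau=\int_0^\tau\!\!\int(q-n\rho)\,dxdt\ge-C\big(\eta^{1/4}+\beta+C_\beta\sigma+\tau^{-1/8}\big)\tau .\]
Letting $\tau\to\infty$, then $\sigma\to0$, and then $\beta,\eta\to0$, we obtain $E\ge0$.
\end{proof}

\end{document}
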